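\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Ext}{\operatorname{Ext}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\begin{document}
\title{\Large\textbf{Homeomorphic but Not Diffeomorphic\\ Surfaces of General Type with $\mathbf{p_g=0}$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct two smooth minimal complex surfaces of general type with $p_g=0$ which are homeomorphic but not diffeomorphic.
Both have $K^2=4$ and fundamental group $(\Z/3\Z)^2$.
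They are distinguished by the image of the canonical class in the second homology of the fundamental group.
\end{abstract}

\section{Introduction}

A minimal surface of general type with $p_g=0$ has $q=0$ and $1\le K^2\le 9$, so these surfaces form finitely many families.
Much of the work on them consists in finding new families and telling them apart (cf.~\cite{BCP}).
For example, Y.~Chen \cite{Chen} constructs a family with $K^2=7$ and separates it from the Inoue surfaces by the degree of the bicanonical map.
In most other cases the families are separated by the fundamental group.
This leads to a basic question: does the topology of such a surface determine at least its differentiable structure?

The comparison with surfaces of other Kodaira dimensions is well understood.
Barlow's surface \cite{Barlow} is homeomorphic but not diffeomorphic to a Del Pezzo surface \cite{Kotschick}.
Further simply connected examples have been constructed for $K^2=2,3,4$ in \cite{LP,PPS}, and recently for $K^2=5,6$ in \cite{Szabo}.
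There are also pairs of homeomorphic, non-diffeomorphic surfaces which are both minimal of general type (cf.~\cite{Salvetti,Ebeling}).
These pairs have $p_g>0$, and they are distinguished by the divisibility of the canonical class.
When $p_g=0$, the divisibility of $K$ modulo torsion is determined by the intersection form, and as far as we know no such pair has been found.

In this article we show that the answer to the question is negative.
\emph{There are two minimal surfaces of general type $S_1$ and $S_2$, with $p_g=0$, $K^2=4$ and fundamental group $G=(\Z/3\Z)^2$, which are homeomorphic but not diffeomorphic} (Theorem~\ref{thm:main}).

Each surface is obtained by deforming a union of two smooth surfaces.
For $S_1$ we glue a plane to a blown-up bielliptic surface along an elliptic curve.
For $S_2$ we glue an elliptic ruled surface to a blown-up bielliptic surface along a curve of genus $2$.
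We do not need these unions to have unobstructed deformations: a dimension count shows that the double curve can be smoothed.

The Poincar\'e dual of the canonical class has an image in $H_2(G,\Z)\cong\Z/3\Z$.
We show that this image is zero for $S_1$ and nonzero for $S_2$.
The differentiable invariance of the canonical class then separates the two surfaces.
The homeomorphism comes from the results of Kreck \cite{Kreck} and Hambleton--Kreck \cite{HK}.
Related constructions are discussed in Section~6.

\section{Certain bielliptic surfaces}

Let $\omega=e^{2\pi i/3}$, $\theta=1+2\omega=\sqrt{-3}$, $R=\Z[\omega]$ and $L=\Z\oplus\Z\theta$.
Then $[R:L]=2$, $\theta R=(1-\omega)R$ and $R/\theta R=\Z/3\Z$. Put
$$\Lambda_1=L\times R,\qquad \Lambda_2=\{(l,m)\in\Lambda_1 \mid l\equiv m \bmod \theta R\}.$$
For $\tau\in\C$ close to $1$, denote by $l\mapsto l_\tau$ the $\mathbb{R}$-linear map of $\C$ sending $1$ to $\tau$ and fixing $\theta$.
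Consider the transformations of $\C^2$
$$(l,m)\colon (x,y)\mapsto(x+l_\tau,\,y+m),\qquad \gamma\colon (x,y)\mapsto (x+\theta/3,\,\omega y).$$
For $i=1,2$, the map $\gamma$ normalizes $\Lambda_i$ and $\gamma^3=(\theta,0)\in\Lambda_i$.
So $\Lambda_i$ has index $3$ in $\Gamma_i:=\langle\Lambda_i,\gamma\rangle$.
Let $B_{i,\tau}=\C^2/\Gamma_i$ and $B_i=B_{i,1}$.
The surface $B=B_{i,\tau}$ has the following properties.

\begin{enumerate}
\item $B$ is a bielliptic surface with fundamental group $\Gamma_i$. It has $q=1$ and $p_g=0$, and contains no rational curve.

Indeed, an element of $\Gamma_i\setminus\Lambda_i$ translates $x$ by a nonzero number, so the action is free.

\item $c_1(B)=0$ in $H^2(B,\Z)$.

Let $\rho\colon\C\to\mathbb{R}$ be $\mathbb{R}$-linear with $\rho(\tau)=0$ and $\rho(\theta)=-1$.
Then $e^{2\pi i\rho(x)}dx\wedge dy$ is an invariant, nowhere vanishing smooth section of the canonical bundle.

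It follows that $D^2=2p_a(D)-2\ge0$ for every irreducible curve $D$.
By the index theorem, $D$ is ample if $D^2>0$.

\item $H^0(T_B)=\C\,\partial_x$, and $H^1(T_B)=H^1(\O_B)\,\partial_x$ has dimension $1$.

This is seen by taking the $\gamma$-invariant part of the cohomology of the torus $\C^2/\Lambda_i$.

\item The coordinate $x$ gives the Albanese map $\alpha\colon B\to A:=\C/(\Z\tau+\Z\theta/3)$.
If $i=2$, then $\alpha_*\colon H_1(B,\Z)\to H_1(A,\Z)$ is an isomorphism.

Indeed, $\Gamma_2\to\pi_1(A)$ is surjective, and both its kernel and the commutator subgroup of $\Gamma_2$ are equal to $\{0\}\times\theta R$.
\end{enumerate}

For $\tau=1$, the stabilizer of the line $y=x$ in either group $\Gamma_i$ is $\{(l,l)\mid l\in L\}$.
So the elliptic curve $\C/L$ is immersed in $B_i$, birationally onto a curve $D_i$.
It has degree $3$ over $A$.

\begin{lemma}\label{le:elliptic}
\begin{enumerate}
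\item The singularities of $D_1$ are two ordinary triple points, and $D_1^2=12$.
\item The singularities of $D_2$ are two nodes, and $D_2^2=4$.
\item The normal closure of $\pi_1(\C/L)$ in $\Gamma_1$ is the kernel of the surjection
\begin{equation}\label{eq:psi}
\psi\colon\Gamma_1\to \Z/3\Z\times R/\theta R=G,\qquad (l,m)\gamma^k\mapsto (k,\ m-l).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\ell_k=y-\omega^k(x-k\theta/3)$ for $k=0,1,2$, and $I_1=R$, $I_2=\theta R$.
The translates of the line $y=x$ under $\Gamma_i$ are the lines $\ell_k=c$ with $c\in I_i$.
They have three distinct directions, and
\begin{equation}\label{eq:lines}
\ell_0+\omega\ell_1+\omega^2\ell_2=\omega^2.
\end{equation}
On the line $\ell_0=0$, for $k=1,2$, the condition $\ell_k\in I_i$ says that $x$ lies in a certain coset of $\theta^{-1}I_i$.
This gives six points of $\C/L$ if $i=1$, and two points if $i=2$.
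By \eqref{eq:lines}, the sets obtained for $k=1$ and $k=2$ coincide if $i=1$, and are disjoint if $i=2$.
So $D_1$ has two ordinary triple points and $D_2$ has two nodes.
The self-intersection numbers follow from adjunction.

The map $\psi$ is a well defined homomorphism, because $\omega\equiv 1$ modulo $\theta R$ and $\gamma^3=(\theta,0)$.
Its kernel contains the normal closure $N$ in question.
On the other hand, $N$ contains $(l,\omega^kl)$ for all $l\in L$ and all $k$.
So it contains $\{0\}\times\theta R$, and hence $\Lambda_2$.
Since $[\Gamma_1:\Lambda_2]=9$, we get $N=\ker\psi$.
\end{proof}

We now smooth one of the two nodes of $D_2$.

\begin{proposition}\label{prop:genus2}
For some $\tau$, the surface $B=B_{2,\tau}$ contains an irreducible curve $D$ with the following properties.
\begin{enumerate}
\item $D^2=4$, and the only singularity of $D$ is a node. Its normalization $C$ has genus $2$, and the induced map $\varphi\colon C\to A$ has degree $3$.
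\item $\pi_1(C)\to\pi_1(B)$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The surfaces $B_{2,\tau}$ form a smooth family over a small disc.
Since $h^2(\O)=0$ and $h^1(\O)$ is constant, the ample line bundle $\O(D_2)$ extends to the family.
By Kodaira vanishing and Riemann--Roch, it has two independent sections on every fiber.
So the corresponding pencils form a $\PP^1$-bundle over the disc.
Let $U$ be a small neighborhood of the point $[D_2]$ in this smooth surface.

The curves parameterized by $U$ are reduced and irreducible, of arithmetic genus $3$ and of degree $3$ over the Albanese curve.
Each has at most one node near each node of $D_2$, and no other singularity.
The locus in $U$ where the first node persists is the zero set of one holomorphic function and contains $[D_2]$.
Hence it is uncountable.
It suffices to show that only countably many curves in $U$ have two nodes.

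Such a curve has geometric genus $1$.
So it is the image of an affine line in $\C^2$ whose stabilizer in $\Lambda_2$ has rank $2$.
The line is not parallel to a coordinate axis, because the curve has positive self-intersection.
If $(l,m),(l',m')$ is a basis of the stabilizer, then $l,l'$ are independent and $l'_\tau/l_\tau=m'/m$.
The left side is a nonconstant M\"obius function of $\tau$, so only countably many values of $\tau$ occur.
For each of them the pencil has a base point, and only countably many such lines pass through its preimages.
This proves (1).

(2) If $\varphi_*\colon H_1(C,\Z)\to H_1(A,\Z)$ were not surjective, then $\varphi$ would factor through an isogeny of degree $3$, and $C$ would be elliptic.
So $H_1(C,\Z)\to H_1(B,\Z)$ is surjective by property (4).

We finish with an argument of Nori \cite{Nori}.
Assume that the image of $\pi_1(C)$ is a proper subgroup of $\Gamma_2$.
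Since $\Gamma_2$ is finitely generated and virtually abelian, the image lies in a subgroup of finite index $n>1$.
Let $p\colon B'\to B$ be the corresponding \'etale cover.
Then $C$ maps birationally onto a curve $D'\subset B'$, and
$$D'^2=2p_a(D')-2\ge2,\qquad D'\cdot p^*D=4,\qquad (p^*D)^2=4n.$$
The index theorem gives $8n\le16$, so $n=2$.
This contradicts the surjectivity on $H_1$.
\end{proof}

Let $Y_1$ be the blowup of $B_1$ at the two triple points of $D_1$, and let $C_1$ be the strict transform of $D_1$.
Let $Y_2$ be the blowup of $B_{2,\tau}$ at the node of $D$, and let $C_2$ be the strict transform of $D$.
Thus $C_i$ is a smooth curve of genus $i$.

\begin{proposition}\label{prop:Y}
The divisors $K_{Y_i}+C_i$ are nef, and
\begin{enumerate}
\item $C_1^2=-6$, $(K_{Y_1}+C_1)^2=4$ and $h^1(T_{Y_1}(-\log C_1))=0$;
\item $C_2^2=0$, $(K_{Y_2}+C_2)^2=3$ and $h^1(T_{Y_2}(-\log C_2))\le1$.
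\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $i$.
Let $\sigma\colon Y\to B$ be the blowup, with exceptional curves $E_j$, and let $m=CE_j$.
So $m=3$ in case (1) and $m=2$ in case (2).
The divisor $K_Y+C$ is numerically equivalent to $C+\sum E_j$.
It has degree $2g(C)-2\ge0$ on $C$ and degree $m-1$ on $E_j$.
This gives the nefness and the intersection numbers.

Let $N=\sigma^*T_B|_C/T_C$ be the normal bundle of the immersion $C\to B$, and let $\K$ be the kernel of the surjection $\sigma^*T_B\to N$.
The sheaf $T_Y(-\log C)$ is the kernel of $T_Y\to\O_C(C)$.
Moreover, $\sigma^*T_B/T_Y=\bigoplus\O_{E_j}(1)$ and $\O_C(C)=N(-\sum E_j|_C)$.
The snake lemma gives
$$0\to T_Y(-\log C)\to\K\to\bigoplus\O_{E_j}(1-m)\to0.$$
Hence $h^1(T_Y(-\log C))\le h^1(\K)$. There is an exact sequence
\begin{equation}\label{eq:K}
H^0(T_B)\to H^0(N)\to H^1(\K)\to H^1(T_B)\to H^1(N).
\end{equation}

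In case (1), the vector field $\partial_x$ is everywhere transverse to the immersed curve, so it trivializes $N$.
By property (3), the first and last maps in \eqref{eq:K} are the pullback maps $H^k(\O_B)\to H^k(\O_C)$ for $k=0,1$.
Both are isomorphisms, since $C\to A$ is an isogeny. So $H^1(\K)=0$.

In case (2), $N=K_C\otimes\sigma^*K_B^{-1}|_C$.
The bundle $K_B$ is given by a nontrivial unitary character of $\pi_1(B)$.
By Proposition~\ref{prop:genus2}~(2), its pullback to $C$ is nontrivial of degree $0$.
So $h^0(N)=1$, and $H^0(N)$ is spanned by the image of $\partial_x$.
Hence $h^1(\K)\le h^1(T_B)=1$.
\end{proof}

Next we embed each $C_i$ in a second surface $W_i$.
Let $W_1=\PP^2$, with $C_1$ embedded as a cubic.
For $C_2$ we use the complementary elliptic quotient (cf.~\cite{Kuhn}).

\begin{lemma}\label{le:W}
There are an elliptic curve $A'$ and a $\PP^1$-bundle $W_2\to A'$ containing $C_2$ as a trisection, such that:
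\begin{enumerate}
\item the map $\varphi'\colon C_2\to A'$ is surjective on $H_1(\,\cdot\,,\Z)$, and $\varphi_*(\ker\varphi'_*)=3H_1(A,\Z)$;
\item on $W_2$ we have $C_2^2=3$, and $K_{W_2}+C_2$ is nef with $(K_{W_2}+C_2)^2=1$;
\item $H^1(T_{W_2}(-C_2))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P\subset H_1(C_2,\Z)$ be the image of the transfer map of $\varphi$.
Since $\varphi_*$ is surjective, $P=(\ker\varphi_*)^\perp$ is primitive.
The intersection form on $P$ has determinant $(\deg\varphi)^2=9$, and $\varphi_*P=3H_1(A,\Z)$.
Let $A'=J(C_2)/\varphi^*A$ and let $\varphi'\colon C_2\to A'$ be the natural map.
Then $\varphi'_*$ is surjective with kernel $P$, and the transfer map of $\varphi'$ has image $P^\perp$.
The lattices $P$ and $P^\perp$ have the same determinant, so $\deg\varphi'=3$.
A triple cover of smooth curves embeds in a $\PP^1$-bundle over the base \cite{Miranda}.
This defines $W_2$ and proves (1).

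Write $W=W_2$ and $C=C_2$, and let $F$ be a fiber.
Numerically $C\equiv-\frac32K_W+nF$ for some $n\in\mathbb{Q}$, and $K_W^2=0$.
So $C^2=6n$ and $K_WC=-2n$. Adjunction gives $n=\frac12$.
Hence $C^2=3$ and $(K_W+C)^2=1$. In particular $C$ is nef and big.
The only $K_W$-negative extremal ray is spanned by $F$, and $(K_W+C)F=1$.
So $K_W+C$ is nef by the cone theorem.

Finally, consider $0\to T_{W/A'}(-C)\to T_W(-C)\to\O_W(-C)\to0$.
The first term has degree $-1$ on $F$, so it has no cohomology.
The last term has $H^1=0$ because $C$ is nef and big. This proves (3).
\end{proof}

\section{Construction of surfaces of general type}

Let $C$ be a smooth irreducible curve of genus $g$, embedded in two smooth projective surfaces $W$ and $Y$.
Let $X=W\cup_CY$ be the normal crossing surface obtained by gluing them along $C$.
Its dualizing sheaf $\omega_X$ restricts to $K_W+C$ and $K_Y+C$. Put
$$d=(C^2)_W+(C^2)_Y,\qquad k=(K_W+C)^2+(K_Y+C)^2.$$
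We impose four conditions.
\begin{enumerate}
\renewcommand{\labelenumi}{(\Alph{enumi})}
\item $p_g(W)=p_g(Y)=0$, and $H^1(\O_W)\oplus H^1(\O_Y)\to H^1(\O_C)$ is an isomorphism.
\item $K_W+C$ and $K_Y+C$ are nef, and $k>0$.
\item $d>0$ and $d>2g-2$.
\item $h^1(T_W(-C))+h^1(T_Y(-\log C))<10-2k$.
\end{enumerate}

\begin{proposition}\label{prop:smoothing}
Under these conditions, there are a smooth minimal surface of general type $S$ with $p_g(S)=q(S)=0$ and $K_S^2=k$, and a continuous map $c\colon S\to X$, such that $c$ induces an isomorphism of fundamental groups and
\begin{equation}\label{eq:c}
c_*[S]=[W]+[Y],\qquad c^*c_1(\omega_X)=c_1(K_S).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the dimension count.}
By (A), $H^1(\O_X)=H^2(\O_X)=0$.
Let $\Theta=\mathcal{H}om(\Omega_X,\O_X)$ and $\T=\mathcal{E}xt^1(\Omega_X,\O_X)$.
Then $\T=N_{C/W}\otimes N_{C/Y}$ is a line bundle of degree $d$ on $C$ (cf.~\cite{Friedman}), and $H^1(\T)=0$ by (C).
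A section of $\Theta$ is a pair of vector fields which are tangent to $C$ and agree on $C$.
This gives exact sequences
\begin{gather}
0\to\Theta\to T_W(-\log C)\oplus T_Y(-\log C)\to T_C\to0,\label{eq:theta1}\\
0\to T_W(-C)\to\Theta\to T_Y(-\log C)\to0.\label{eq:theta2}
\end{gather}
For $V=W,Y$, Riemann--Roch gives $\chi(T_V(-\log C))=2K_V^2-10\chi(\O_V)-(C^2)_V+g-1$.
We also have $k=K_W^2+K_Y^2+8(g-1)-d$ and $\chi(\O_W)+\chi(\O_Y)+g-1=1$.
So \eqref{eq:theta1} gives $\chi(\T)-\chi(\Theta)=10-2k$.

Since $X$ is a reduced local complete intersection, the base $\mathrm{Def}(X)$ of its Kuranishi family is the zero locus of a holomorphic map germ $\Ext^1(\Omega_X,\O_X)\to\Ext^2(\Omega_X,\O_X)$, with tangent space $\Ext^1(\Omega_X,\O_X)$ \cite{Palamodov}.
The exact sequence
$$0\to H^1(\Theta)\to\Ext^1(\Omega_X,\O_X)\to H^0(\T)\to H^2(\Theta)\to\Ext^2(\Omega_X,\O_X)\to0$$
together with \eqref{eq:theta2} and (D) yields
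\begin{equation}\label{eq:dim}
\dim\mathrm{Def}(X)\ \ge\ h^1(\Theta)+h^0(\T)-h^2(\Theta)\ \ge\ 10-2k\ >\ h^1(\Theta).
\end{equation}

\emph{Step 2: a deformation which smooths the double curve.}
Fix $p\in C$. By the Morse lemma with parameters, the Kuranishi family is given near $p$ by an equation $xy=h(z,s)$, where $s\in\mathrm{Def}(X)$ and $h(z,0)=0$.
Let $V_0\subset\mathrm{Def}(X)$ be the subspace defined by all the Taylor coefficients of $h$ with respect to $z$.
The image in $H^0(\T)$ of a tangent vector $v$ is represented near $p$ by $\partial_vh(z,0)$.
As $C$ is irreducible, the tangent space of $V_0$ is $H^1(\Theta)$.
By \eqref{eq:dim}, there is an arc $\Delta\to\mathrm{Def}(X)$ through the origin which is not contained in $V_0$.
Let $f\colon\X\to\Delta$ be the induced family, with fibers $X_t$. We shrink $\Delta$ when necessary.

Near $p$, the space $\X$ has an equation
\begin{equation}\label{eq:local}
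xy=t^mu(z,t),\qquad m\ge1,\quad u(z,0)\not\equiv0.
\end{equation}
Here $m$ is the length of the singular scheme of $f$ transverse to a general point of $C$, so it does not depend on the coordinates.
Since $C$ is connected, there is an equation \eqref{eq:local} at every point of $C$, with the same $m$.
So for $t\ne0$, the surface $X_t$ has at most rational double points of type $A$.

We claim that $u$ vanishes at some point of $C$.
Otherwise $mW$ and $mY$ are Cartier divisors on $\X$, locally defined by $x$ and $y$.
Their degrees on $C$ are $(C^2)_Y$ and $(C^2)_W$, and their sum is the divisor of $t^m$.
Then $d=0$, which contradicts (C).

\emph{Step 3: the surface $S$.}
The space $\X$ retracts by deformation onto $X$, and $H^2(\X,\O_\X)=0$.
Choose ample classes on $W$ and $Y$ with the same degree on $C$.
They come from a class in $H^2(X,\Z)=H^2(\X,\Z)$, hence from a line bundle on $\X$.
So $f$ is projective.

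By (B), $\omega_X$ is nef.
A component of the relative Hilbert scheme which parameterizes curves of negative canonical degree is proper over $\Delta$ and does not meet the central fiber.
There are countably many such components.
So $K_{X_t}$ is nef for $t$ outside a countable set.
Fix such a $t$, real and positive, and let $S$ be the minimal resolution of $X_t$.
Then $K_S$ is nef, $K_S^2=k>0$, and $p_g(S)=q(S)=0$ by semicontinuity.
Let $c$ be the composition $S\to X_t\subset\X\to X$.
The relations \eqref{eq:c} hold because $X_t$ and $X$ are homologous in $\X$, and $\omega_{\X/\Delta}$ is a line bundle.

\emph{Step 4: the fundamental group.}
Resolving rational double points does not change the fundamental group.
Let $\X^+$ and $\X^\circ$ be the parts of $\X$ lying over the real numbers $t\ge0$ and $t>0$.
They are homotopy equivalent to $X$ and $X_t$ respectively.
Each point $p\in X$ has a basis of neighborhoods in $\X^+$ whose intersections with $\X^\circ$ are homotopy equivalent to the Milnor fiber $M_p$ of $f$.

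If $p\notin C$, then $M_p$ is a ball.
If $p\in C$, then $M_p$ is given by \eqref{eq:local} in a polydisc, with $t$ small and fixed.
Its projection to the $z$-disc has a section, obtained by fixing a nonzero value of $x$.
The fibers are annuli, except over the zeros of $u$, where they are contractible.
So $M_p$ is connected, and $\pi_1(M_p)$ is generated by the core circle of an annulus.
This circle is null-homotopic if $u(p)=0$.

The core circles at the various points of $C$ are freely homotopic in $\X^\circ$, up to orientation.
By the claim in Step~2, all the maps $\pi_1(M_p)\to\pi_1(\X^\circ)$ are therefore trivial.
So a covering space of $\X^\circ$ is trivial over every $M_p$.
Since the $M_p$ are connected, it extends uniquely to a covering space of $\X^+$, and the same holds for morphisms of covering spaces.
Hence $\pi_1(\X^\circ)\to\pi_1(\X^+)$ is an isomorphism.
\end{proof}

\begin{theorem}\label{thm:surfaces}
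For $i=1,2$, the surface $W_i\cup_{C_i}Y_i$ satisfies \emph{(A)--(D)}.
The resulting surface $S_i$ is a smooth minimal surface of general type with $p_g=0$, $K^2=4$ and $\pi_1(S_i)\cong G$.
\end{theorem}

\begin{proof}
Condition (A) holds because $C_1\to A$ and $J(C_2)\to A'\times A$ are isogenies.
By Proposition~\ref{prop:Y} and Lemma~\ref{le:W}, the divisors in (B) are nef, and we have the following values.
$$\begin{array}{c|ccccc}
i&g&d&k&h^1(T_W(-C))&h^1(T_Y(-\log C))\\ \hline
1&1&9-6&0+4&1&0\\
2&2&3+0&1+3&0&\le1
\end{array}$$
Here we used $T_{\PP^2}(-3)\cong\Omega_{\PP^2}$.
In both cases $d=3$ and $10-2k=2$, so (B), (C) and (D) hold.

By van Kampen's theorem, $\pi_1(S_i)$ is the pushout of $\pi_1(W_i)\leftarrow\pi_1(C_i)\to\pi_1(Y_i)$.
For $i=1$ this is $G$, by Lemma~\ref{le:elliptic}~(3).
For $i=2$, the right arrow is surjective by Proposition~\ref{prop:genus2}.
So $\pi_1(S_2)$ is a quotient of $\pi_1(W_2)=H_1(A',\Z)$, and it is abelian.
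By property (4) and Lemma~\ref{le:W}~(1),
$$\pi_1(S_2)=H_1(A,\Z)/\varphi_*(\ker\varphi'_*)=H_1(A,\Z)/3H_1(A,\Z)\cong G.\qedhere$$
\end{proof}

\section{The canonical class}

Let $S$ be a smooth projective surface with fundamental group $G$, and let $\mu\colon S\to BG$ classify its universal cover.
We consider the two classes
$$\mu_*[S]\in H_4(G,\Z),\qquad \kappa(S):=\mu_*\bigl(c_1(K_S)\cap[S]\bigr)\in H_2(G,\Z)=\textstyle\bigwedge^2G\cong\Z/3\Z.$$
Their vanishing does not depend on the identification of $\pi_1(S)$ with $G$.

\begin{proposition}\label{prop:classes}
\begin{enumerate}
\item $\mu_*[S_1]=0$ and $\kappa(S_1)=0$.
\item $\mu_*[S_2]=0$ and $\kappa(S_2)\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:smoothing}, $\mu$ factors up to homotopy through the classifying map of $W_i\cup Y_i$, which we also denote by $\mu$.
Regarding divisors as homology classes, \eqref{eq:c} gives
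$$\mu_*[S_i]=\mu_*[W_i]+\mu_*[Y_i],\qquad \kappa(S_i)=\mu_*(K_{W_i}+C_i)+\mu_*(K_{Y_i}+C_i).$$

(1) The plane $W_1$ is simply connected, so it contributes nothing.
On $Y_1$, the map $\mu$ factors through the map $B_1\to BG$ defined by $\psi$.
We have $\mu_*K_{Y_1}=0$ because $c_1(B_1)=0$.
We have $\mu_*C_1=0$ because $\pi_1(C_1)$ maps trivially to $G$.
So $\kappa(S_1)=0$.

By the K\"unneth formula, $H_4(G,\Z)$ is killed by $3$, so it injects into $H_4(G,\F_3)$.
It remains to show that $H^4(G,\F_3)$ pulls back to zero on $B_1$.
Let $a,b\in H^1(B_1,\F_3)$ be the two components of \eqref{eq:psi}, and let $\beta$ be the Bockstein operator.
The image of $H^4(G,\F_3)$ is spanned by
$$(\beta a)^2,\quad \beta a\,\beta b,\quad ab\,\beta a,\quad(\beta b)^2,\quad ab\,\beta b.$$
Separating the real and imaginary parts of $x$, we see that $B_1$ is diffeomorphic to $S^1\times Q$, where $Q$ is a closed orientable $3$-manifold.
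The class $a$ is the reduction of an integral class pulled back from $Q$, namely the translation of $\operatorname{Im}x$ measured in units of $\sqrt3/3$.
So $\beta a=0$.
The class $\beta b$ is also pulled back from $Q$, so $(\beta b)^2=0$.
Finally, $\beta b$ is the reduction of a torsion class in $H^2(Q,\Z)$.
So $a\,\beta b$ is the reduction of a torsion class in $H^3(Q,\Z)\cong\Z$, and it vanishes.
All five classes are zero.

(2) The restrictions of $\mu$ to $W_2$ and $Y_2$ factor up to homotopy through the curves $A'$ and $A$; for $Y_2$ this is property (4).
So $\mu_*[S_2]=0$.
The divisor $K_{Y_2}+C_2$ has degree $3$ over $A$, so its image in $H_2(G,\Z)$ is zero.
The divisor $K_{W_2}+C_2$ has degree $-2+3=1$ over $A'$.
Thus $\kappa(S_2)$ is the image of $[A']$.
Since $H_1(A',\Z)\to G$ is surjective, this image generates $\bigwedge^2G$.
\end{proof}

We use the following consequence of Seiberg--Witten theory, which includes the case $p_g=0$ (cf.~\cite{FM,Brussee}):
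\emph{an orientation preserving diffeomorphism between minimal surfaces of general type carries the canonical class to plus or minus the canonical class.}
We need this only modulo torsion.

\begin{theorem}\label{thm:diff}
$S_1$ and $S_2$ are not diffeomorphic.
\end{theorem}

\begin{proof}
Suppose that $\Phi\colon S_1\to S_2$ is a diffeomorphism.
Both surfaces have signature $K^2-8\chi=-4$, so $\Phi$ preserves the orientation.
Hence $\Phi^*c_1(K_{S_2})=\pm c_1(K_{S_1})+\eta$ with $\eta$ torsion.
Identify the fundamental groups by $\Phi$.
By the universal coefficient theorem, $\eta=\mu^*\eta_0$ for some $\eta_0\in H^2(G,\Z)$. Then
$$\kappa(S_2)=\pm\kappa(S_1)+\eta_0\cap\mu_*[S_1]=0,$$
which contradicts Proposition~\ref{prop:classes}.
\end{proof}

\section{The homeomorphism type}

In this section all $4$-manifolds are connected and oriented. We rely on three results.

\begin{enumerate}
\renewcommand{\labelenumi}{(\Roman{enumi})}
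\item (Kreck \cite[Theorem~C]{Kreck}.)
Let $M,M'$ be closed smooth $4$-manifolds with fundamental group $\pi$, whose universal covers are not spin.
Assume that they have the same Euler number, the same signature and the same image of the fundamental class in $H_4(\pi,\Z)$.
Then $M\#r(S^2\times S^2)$ and $M'\#r(S^2\times S^2)$ are diffeomorphic for some $r$.

\item (Hambleton--Kreck \cite[Theorem~B]{HK}.)
Let $M,M'$ be closed topological $4$-manifolds with finite fundamental group, such that $M\#r(S^2\times S^2)$ and $M'\#r(S^2\times S^2)$ are homeomorphic.
If $M$ has a topological connected summand $S^2\times S^2$, then $M$ and $M'$ are homeomorphic.

\item (Freedman; cf.~\cite[Section~10.3]{FQ}.)
Let $M$ be a closed $4$-manifold with finite fundamental group, and let $\lambda$ be the $\Z[\pi_1(M)]$-valued intersection form on $\pi_2(M)$.
If $v_1,v_2\in\pi_2(M)$ satisfy $\lambda(v_1,v_1)=\lambda(v_2,v_2)=0$ and $\lambda(v_1,v_2)=1$, then $M$ has a topological connected summand $S^2\times S^2$.
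\end{enumerate}
The usual statement of (III) also asks that the reduced self-intersection numbers of $v_1,v_2$ vanish.
In an oriented manifold this follows from $\lambda(v_j,v_j)=0$.

Since $b^+=1$ for our surfaces, the summand required in (II) has to account for the whole positive part of the intersection form.
We find it in a model manifold.

\begin{lemma}\label{le:model}
There is a closed smooth $4$-manifold $M$ with fundamental group $G$, Euler number $8$, signature $-4$ and $\mu_*[M]=0$, which has a topological connected summand $S^2\times S^2$.
\end{lemma}

\begin{proof}
Let $N$ be a $4$-dimensional handlebody with one $0$-handle, two $1$-handles and three $2$-handles, realizing the presentation
$$G=\langle g_1,g_2\mid g_1^3,\ g_2^3,\ g_1g_2g_1^{-1}g_2^{-1}\rangle.$$
Choose the framings so that $N$ is spin, and let $Z=\partial(N\times[0,1])$ be its double (cf.~\cite{KS}).
Then $Z$ is spin, with fundamental group $G$ and Euler number $4$.
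It bounds over $BG$, so its signature and $\mu_*[Z]$ are zero.
The manifold $M=Z\#4\overline{\C\PP}{}^2$ has the stated invariants.

Let $\varepsilon\colon\Z[G]\to\Z$ be the augmentation, and let $\mathfrak m=\varepsilon^{-1}(3\Z)$.
Put $n_j=1+g_j+g_j^2$.
In the chain complex of the universal cover of $N$, the $2$-handles $h_j$ and the $1$-handles $x_j$ satisfy
$$\partial h_1=n_1x_1,\qquad\partial h_2=n_2x_2,\qquad\partial h_3=(1-g_2)x_1+(g_1-1)x_2.$$
So
$$z=(g_1+g_2-2)h_1+(g_2-1)h_2+n_1h_3$$
is a cycle. It defines an element of $\pi_2(N)$, and hence of $\pi_2(Z)$.
Its three coefficients generate the ideal $(g_1-1,g_2-1,3)=\mathfrak m$.

The doubles of the cocores of the $2$-handles are disjoint embedded spheres $s_1,s_2,s_3\subset Z$ with trivial normal bundles.
So $\lambda$ vanishes on the submodule $\Sigma\subset\pi_2(Z)$ which they span.
Up to a unit, $\lambda(z,s_j)$ is the coefficient of $h_j$ in $z$.
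Therefore $\lambda(z,\Sigma)=\mathfrak m$.

The image of $z$ in $H_2(Z,\Z)$ is three times the class of $h_3$, and $Z$ is spin.
So $\varepsilon(\lambda(z,z))$ is divisible by $18$.
The element $\lambda(z,z)$ is hermitian and $G$ has no element of order $2$.
It follows that its coefficient at the identity is even, and we can write $\lambda(z,z)-6=r+\bar r$ with $r\in\Z[G]$.
Applying $\varepsilon$ shows that $r\in\mathfrak m$.
Choose $s\in\Sigma$ with $\lambda(z,s)=-r$. Then $\lambda(z+s,z+s)=6$.

Let $e_1,\dots,e_4\in\pi_2(M)$ be the exceptional spheres, and put $w=z+s+e_1+2e_2$.
Then $\lambda(w,w)=6-1-4=1$.
The classes $v_1=w+e_3$ and $v_2=w+e_4$ satisfy the hypothesis of (III).
\end{proof}

\begin{theorem}\label{thm:main}
The minimal surfaces of general type $S_1$ and $S_2$, with $p_g=0$ and $K^2=4$, are orientedly homeomorphic but not diffeomorphic.
\end{theorem}

\begin{proof}
Each $S_i$ has fundamental group $G$, Euler number $8$ and signature $-4$.
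By Proposition~\ref{prop:classes}, $\mu_*[S_i]=0$.
The same holds for the manifold $M$ of Lemma~\ref{le:model}.
The three universal covers have signature $-36$, so none of them is spin, by Rokhlin's theorem.
By (I) and (II), each $S_i$ is homeomorphic to $M$.
These homeomorphisms preserve the orientation, because the signature is nonzero.
Theorem~\ref{thm:diff} completes the proof.
\end{proof}

\section{Remarks on related questions}

Franciosi, Pardini and Rollenske \cite{FPR} use curves of genus $1$ and $2$ on bielliptic and elliptic ruled surfaces to describe Gorenstein stable surfaces with $K^2=\chi=1$.
The degenerate surfaces of Section~3 are of a similar kind.
Topologically, Proposition~\ref{prop:smoothing} is an algebraic version of the symplectic sum.
Symplectic sums along curves of genus $2$ are a standard source of small exotic $4$-manifolds (cf.~\cite{AP}).

Theorem~\ref{thm:main} also gives two minimal symplectic $4$-manifolds with $b^+=1$ and $c_1^2>0$ which are homeomorphic but not diffeomorphic.
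It shows moreover that $S_2$ is deformation equivalent neither to $S_1$ nor to its complex conjugate.

Our method has two limits.
The class $\kappa$ vanishes for a simply connected surface, so we cannot decide whether simply connected minimal surfaces of general type with $p_g=0$ and the same $K^2$ are diffeomorphic.
Also, condition (D) forces $K^2\le4$.
So the question of the introduction is not settled here for larger values of $K^2$, in particular for the value $K^2=7$ studied in \cite{Chen}.

\end{document}
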